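\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{The local lifting property and exactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a discrete group whose full $C^*$-algebra has Kirchberg's local lifting property (LLP) must be exact. The same conclusion follows from the LLP for any crossed product of a unital $C^*$-algebra by the group. More generally, if one of the $C^*$-algebras of a compact quantum group has the LLP, then the reduced one is exact. It follows that the reduced algebra of an arbitrary compact quantum group has the LLP only when it is nuclear, and, in the Kac case, only when the quantum group is coamenable.
\end{abstract}

\maketitle

\section*{Introduction}

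Nuclearity has several useful weakenings, whose systematic study goes back to Kirchberg \cite{ki1}, \cite{ki2}. One of them is exactness. Another is the local lifting property, or LLP, which asks that the unital completely positive maps into a quotient $C^*$-algebra can be lifted on finite dimensional operator systems. The full $C^*$-algebra of a free group has the LLP without being exact, and the reduced one is exact without having the LLP.

It is a well-known problem to decide for which discrete groups $\Gamma$ the full algebra $C^*(\Gamma)$ has the LLP. Besides the amenable groups and the free groups, many positive examples can be found in \cite{ffw}. The negative results are of two kinds:
\begin{enumerate}
\item Those coming from property (T), or from its relative version. They are due to Ozawa \cite{oz3}, Thom \cite{tho}, and Ioana, Spaas and Wiersma \cite{isw}.

\item The recent theorem, due to Ioana \cite{ioa} and Roydor \cite{roy}, stating that $C^*(F_2\times F_2)$ does not have the LLP.
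\end{enumerate}

The exactness of $\Gamma$ is by definition that of the reduced algebra $C^*_r(\Gamma)$, and it depends only on the coarse geometry of the group \cite{oz1}. Non-exact groups were constructed by Gromov \cite{gro} and Osajda \cite{os1}, \cite{os2}. As far as we know, it was open whether the full $C^*$-algebra of such a group can have the LLP.

For the reduced algebra, Zhao, Dong and Tao \cite{zdt} have just answered a question of Pisier \cite{pi2}, by proving that $C^*_r(\Gamma)$ has the LLP only when $\Gamma$ is amenable. They show that exactness and the LLP together imply nuclearity, and they exclude the non-exact groups by studying certain finite subsets of the Cayley graph.

We show here that the LLP forces exactness whatever the $C^*$-norm is, and that this remains true for all the compact quantum groups of Woronowicz \cite{wor}.

\section{Definitions and main statements}

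This section contains the three main theorems, a comparison with earlier work, the plan of the paper, and a list of the known facts that will be used.

\medskip

(1) We write ``ucp'' for ``unital completely positive''.

\begin{definition}
A unital $C^*$-algebra $A$ has the LLP if for any ucp map $\phi:A\to B/I$, with $I$ an ideal of a unital $C^*$-algebra $B$, and any finite dimensional operator system $S\subset A$, the restriction $\phi_{|S}$ lifts to a ucp map $S\to B$.
\end{definition}

(2) Let $\alpha$ be an action of a discrete group $\Gamma$ on a unital $C^*$-algebra $A_0\neq0$, and let $\omega:\Gamma\times\Gamma\to\mathbb T$ be a normalized 2-cocycle. The algebraic crossed product is spanned by elements $au_s$, with $a\in A_0$ and $s\in\Gamma$, where the $u_s$ are unitaries satisfying:
$$u_sau_s^*=\alpha_s(a)\quad,\quad u_su_t=\omega(s,t)u_{st}$$

By a {\em crossed product of $A_0$ by $\Gamma$} we mean the completion of such an algebra for any $C^*$-norm which dominates the reduced one.

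\begin{theorem}
Let $\Gamma$ be a discrete group. If $C^*(\Gamma)$ has the LLP, then $\Gamma$ is exact.

More generally, if some crossed product of a unital $C^*$-algebra by $\Gamma$ has the LLP, then $\Gamma$ is exact.
\end{theorem}

The converse is false, because of $F_2\times F_2$. The unit is needed, since $c_0(\Gamma)\rtimes\Gamma$ is the algebra of compact operators.

\medskip

(3) Let $G$ be a compact quantum group, with Hopf $*$-algebra $\mathcal O(G)$ and Haar state $h$. By a {\em $C^*$-algebra of $G$} we mean the completion of $\mathcal O(G)$ for any $C^*$-norm which makes $h$ continuous. The largest one is the full algebra, and the smallest one is the reduced algebra $C_r(G)$. We say that $G$ is coamenable when these two coincide, and of Kac type when $h$ is a trace.

\begin{theorem}
Let $G$ be a compact quantum group. If some $C^*$-algebra of $G$ has the LLP, then $C_r(G)$ is exact.
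\end{theorem}

No assumption is made here on the modular structure of $G$, or on the number of its generators. For the reduced algebra we obtain a complete answer:

\begin{theorem}
For any compact quantum group $G$, the algebra $C_r(G)$ has the LLP if and only if it is nuclear. If $G$ is of Kac type, this happens if and only if $G$ is coamenable.
\end{theorem}

{\bf Remark.} Two cases of Theorem 3 are due to Zhao, Dong and Tao \cite{zdt}: the one where $G$ is the dual of a discrete group, and the one where $C_r(G)$ is already known to be exact. Their paper treats the reduced group algebras. Its construction may well be adaptable to $C^*(\Gamma)$, but it relies on Schur products and on the operator norm localization property of the Cayley graph. Our proof is different, and makes no use of the structure of non-exact groups. We do take from \cite{zdt} the nuclearity criterion (D) below, and with it the idea of testing the LLP against $C^*_r(F_2)$.

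\medskip

The main point is that the LLP allows one to move the brackets in a triple tensor product. With $C=C^*_r(F_2)$, we will prove that:
$$A\otimes_{max}\big(B(H)\otimes_{min}C\big)=B(H)\otimes_{min}\big(A\otimes_{max}C\big)$$

We then apply this to the image of a coaction. On the right the coaction can be undone by a unitary conjugation, as in Fell's absorption principle, and so one obtains a minimal norm. On the left it has a completely positive left inverse, and one obtains at least a maximal norm. Tensor norms were compared along a comultiplication by Lance \cite{lan} for groups, and by Banica for quantum groups (\cite{ban}, Proposition 10), in order to deduce amenability from nuclearity.

\medskip

Here is the plan of the paper:

-- $2^{nd}$ section: we prove the above formula.

-- $3^{rd}$ section: we deduce that certain algebras of operators, associated to a family of unitary matrices over an algebra having the LLP, are nuclear.

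-- $4^{th}$ section: for a discrete group, this applies to the uniform Roe algebra. We obtain Theorem 1, and some consequences.

-- $5^{th}$ section: for a compact quantum group, this applies to an algebra $R$ acting on the sum of the irreducible representation spaces. We show that $C_r(G)$ is a subquotient of $\bar R\otimes R$, and we obtain Theorems 2 and 3.

\medskip

{\bf Notations and Reminders:}

\medskip

{\em (A) Tensor products.} The symbol $\odot$ stands for the algebraic tensor product, and, for $C^*$-algebras, $\otimes$ stands for the minimal one. All representations are unital. If $\phi$ is ucp, then $\phi\otimes Id$ is ucp for both $\otimes$ and $\otimes_{max}$. The functor $A\otimes_{max}\cdot$ preserves short exact sequences. See \cite{boz}, Chapter 3.

\medskip

{\em (B) LLP, WEP and exactness.} Lance's weak expectation property (WEP) is stable under tensoring with matrix algebras, and under arbitrary direct products. We will use the following theorem of Kirchberg (\cite{ki1}, \cite{ki2}, see also \cite{boz}, Chapter 13):

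{\em If $A$ has the LLP and $W$ has the WEP, then $A\otimes_{max}W=A\otimes W$.}

Nuclear $C^*$-algebras are exact and have the LLP. Nuclearity is stable under tensor products, and under passing to the conjugate algebra. Exactness passes to subalgebras and, by another theorem of Kirchberg, to quotients (\cite{boz}, Chapter 9).

\medskip

{\em (C) The algebra $C$.} Throughout the paper we set $C=C^*_r(F_2)\subset B(l^2(F_2))$. Two properties of this algebra will be needed:

-- We have $C=W/J$, with $W$ a unital $C^*$-algebra having the WEP. This holds for the reduced algebra of any residually finite group, see \cite{oz2}.

-- There is a sequence of finite rank complete contractions $m_i:C\to C$ such that $\|m_i(c)-c\|\to0$ for any $c\in C$, see \cite{haa}, \cite{dch}.

\medskip

{\em (D) A criterion for nuclearity.} The following is Theorem 3.1 in \cite{zdt}, where it is deduced from Pisier's characterization of injective von Neumann algebras \cite{pi1}:

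{\em A $C^*$-algebra $R$ is nuclear if and only if $R\otimes_{max}C=R\otimes C$.}

As a consequence (Theorem 3.2 in \cite{zdt}), {\em an exact $C^*$-algebra $A$ having the LLP is nuclear}. Indeed, by (A), (B), (C) both $A\otimes_{max}C$ and $A\otimes C$ are then equal to $(A\otimes W)/(A\otimes J)$.

\medskip

{\em (E) Representations.} Let $G$ be a compact quantum group, with comultiplication $\Delta$. We denote by $\widehat G$ a complete set of inequivalent irreducible unitary representations $x\in B(H_x)\otimes\mathcal O(G)$. Their coefficients $x_{ij}$ form a basis of $\mathcal O(G)$. The tensor product $u\otimes x$ has coefficients $(u\otimes x)_{al,bj}=u_{ab}x_{lj}$.

Each finite dimensional unitary representation $x$ comes with a positive invertible operator $\rho_x\in B(H_x)$. We have $\rho_{u\otimes x}=\rho_u\otimes\rho_x$, and $s\rho_x=\rho_ws$ for any $s\in Mor(x,w)$. The quantum dimension $d_x=Tr(\rho_x)=Tr(\rho_x^{-1})$ is additive and multiplicative, and is invariant under conjugation. For $x\in\widehat G$ we fix an orthonormal basis $\{e^x_l\}$ of $H_x$ consisting of eigenvectors of $\rho_x$, with eigenvalues $\rho_{x,l}$. The orthogonality relations are then, for $w,x\in\widehat G$:
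$$h(w_{ki}^*x_{lj})=\delta_{wx}\,\delta_{kl}\,\delta_{ij}\,\frac{1}{d_x\,\rho_{x,l}}$$

We will also use Frobenius reciprocity: the multiplicity of $w$ in $u\otimes x$ equals that of $x$ in $\bar u\otimes w$. See \cite{wor} and \cite{ntu}, Chapter 1.

\section{Triple tensor products}

We fix a Hilbert space $H$, we denote by $\mathcal F$ the directed set of nonzero finite rank projections on $H$, and we consider the following $C^*$-algebra:
$$P=\prod_{p\in\mathcal F}B(pH)\otimes C$$

For $T\in B(H)$ and $c\in C$ we set $[T,c]=(pTp\otimes c)_p\in P$. We first show that the representations of $B(H)\otimes C$ extend to $P$, without leaving their bicommutant.

\begin{lemma}
For any representation $\sigma:B(H)\otimes C\to B(K)$ there is a ucp map
$$\Psi:P\to\sigma(B(H)\otimes C)''$$
such that $\Psi([T,c])=\sigma(T\otimes c)$, for any $T\in B(H)$ and $c\in C$.
\end{lemma}

\begin{proof}
Let $m_i$ be as in Reminder (C), and let $\mathcal U$ be an ultrafilter on $\mathcal F$ containing the sets $\{p\,|\,p\geq q\}$. We view each $B(pH)\otimes C$ inside $B(H\otimes l^2(F_2))$. For $y=(y_p)\in P$ we can then take the following limit, in the weak$^*$ topology:
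$$\Psi_i(y)=\lim_{p\to\mathcal U}\,(Id\otimes m_i)(y_p)$$

The map $\Psi_i$ is completely contractive, as a limit of such maps. Since $m_i(C)$ is finite dimensional, the space $B(H)\odot m_i(C)$ is weak$^*$ closed, and so $\Psi_i$ takes its values in $B(H)\otimes C$. Also, since $pTp\to T$, we have $\Psi_i([T,c])=T\otimes m_i(c)$.

Let $\Psi$ be a cluster point of the maps $\sigma\circ\Psi_i$, for the pointwise weak$^*$ topology. This is a complete contraction into $\sigma(B(H)\otimes C)''$, and $m_i(c)\to c$ gives:
$$\Psi([T,c])=\sigma(T\otimes c)$$

The unit of $P$ being $[1,1]$, the map $\Psi$ is unital, and so it is ucp.
\end{proof}

We can now prove the formula announced in section 1, in the form in which it will be used. Only one inequality is needed, the other one being automatic.

\begin{proposition}
Let $A$ be a unital $C^*$-algebra having the LLP, and let $\pi:A\to B(K)$ and $\sigma:B(H)\otimes C\to B(K)$ be commuting representations. Then
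$$\Big\|\sum_j\pi(a_j)\,\sigma(T_j\otimes c_j)\Big\|\leq\Big\|\sum_jT_j\otimes a_j\otimes c_j\Big\|_{B(H)\otimes(A\otimes_{max}C)}$$
for any finite family of elements $T_j\in B(H)$, $a_j\in A$, $c_j\in C$.
\end{proposition}

\begin{proof}
Let $M$ be the norm on the right, and let $\epsilon>0$. We write $C=W/J$ as in Reminder (C), and we choose lifts $w_j\in W$ of the elements $c_j$.

Let $p\in\mathcal F$. By compression, the element $\sum_jpT_jp\otimes a_j\otimes c_j$ has norm $\leq M$ in $B(pH)\otimes(A\otimes_{max}C)$. This algebra is the quotient of $B(pH)\otimes(A\otimes_{max}W)$ by the ideal $B(pH)\otimes(A\otimes_{max}J)$, and an approximate unit of $J$ provides an approximate unit for this ideal. Thus we can find $e_p\in J$, with $0\leq e_p\leq1$, such that:
$$\Big\|\sum_jpT_jp\otimes a_j\otimes w_j(1-e_p)\Big\|_{B(pH)\otimes(A\otimes_{max}W)}\leq M+\epsilon$$

The same bound holds, a fortiori, for the minimal norm. Consider now the following algebra, and the following elements of it:
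$$\widetilde P=\prod_{p\in\mathcal F}B(pH)\otimes W\quad,\quad y_j=\big(pT_jp\otimes w_j(1-e_p)\big)_p$$

The minimal norm on $A\odot\widetilde P$ can be computed coordinate by coordinate, and so:
$$\Big\|\sum_ja_j\otimes y_j\Big\|_{A\otimes\widetilde P}\leq M+\epsilon$$

The quotient map $\widetilde P\to P$ sends $y_j$ to $[T_j,c_j]$. By composing it with the map in Lemma 1, we obtain a ucp map $\widetilde\Psi:\widetilde P\to\pi(A)'$ such that $\widetilde\Psi(y_j)=\sigma(T_j\otimes c_j)$. It follows that $a\otimes y\mapsto\pi(a)\widetilde\Psi(y)$ extends to a contraction on $A\otimes_{max}\widetilde P$.

But $\widetilde P$ has the WEP, so $A\otimes_{max}\widetilde P=A\otimes\widetilde P$ by Kirchberg's theorem. The norm on the left in the statement is therefore $\leq M+\epsilon$.
\end{proof}

{\bf Remark.} With $C$ replaced by $\mathbb C$, Proposition 1 is the tensor form of the LLP. The interplay between lifting properties, direct products and maximal tensor products used in the proof is familiar from the work of Pisier \cite{pi3}.

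\section{Nuclear algebras from unitary matrices}

In this section $A$ is a unital $C^*$-algebra and $\varphi$ is a state on $A$. We are also given finite dimensional Hilbert spaces $(H_i)_{i\in I}$, and unitaries $U_i\in B(H_i)\otimes A$. We set $H=\oplus_iH_i$, we denote by $T_{ij}\in B(H_j,H_i)$ the blocks of an operator $T\in B(H)$, and we denote by $D\simeq l^\infty(I)$ the algebra of bounded operators acting as a scalar on each $H_i$.

Any representation $\pi:A\to B(K)$ produces a unitary on $H\otimes K$, namely:
$$U^\pi=\bigoplus_i\,(Id\otimes\pi)(U_i)$$

\begin{definition}
An operator $T\in B(H)$ is called regular if there is an element $\delta(T)\in B(H)\odot A$ such that, for any representation $\pi$ of $A$:
$$U^\pi(T\otimes1)(U^\pi)^*=(Id\otimes\pi)(\delta(T))$$
We denote by $\mathcal R$ the set of regular operators, and by $R$ its norm closure.
\end{definition}

This condition can be checked on the blocks, where it reads $U_i(T_{ij}\otimes1)U_j^*=\delta(T)_{ij}$. It is clear that $\mathcal R$ is a $*$-algebra containing $D$, and that $\delta$ is linear.

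Let $\pi_\varphi$ be the GNS representation of $\varphi$, with cyclic vector $\xi$, and let $V$ be the isometry given by $V\eta=U^{\pi_\varphi}(\eta\otimes\xi)$, for $\eta\in H$. We have a ucp map, as follows:
$$E:B(H)\otimes A\to B(H)\quad,\quad E(X)=V^*(Id\otimes\pi_\varphi)(X)V$$

By construction we have $E(\delta(T))=T$ for any $T\in\mathcal R$. In terms of blocks:
$$E(T\otimes a)_{ij}=(Id\otimes\varphi)\big(U_i^*(T_{ij}\otimes a)U_j\big)$$

All our theorems will come from the following statement:

\begin{proposition}
Assume that the following conditions are satisfied:
\begin{enumerate}
\item $E(T\otimes1)\in D$, for any $T\in B(H)$.

\item $E(T\otimes a)\in R$, for any $T\in B(H)$ and any $a$ in a set spanning a dense subspace of $A$.
\end{enumerate}
If $A$ has the LLP, then $R$ is nuclear.
\end{proposition}

\begin{proof}
Let $\beta:R\to B(L)$ and $\gamma:C\to B(L)$ be commuting representations. By Reminder (D), it is enough to prove that for any finite family of elements $T_j\in\mathcal R$ and $c_j\in C$ we have:
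$$\Big\|\sum_j\beta(T_j)\gamma(c_j)\Big\|\leq\Big\|\sum_jT_j\otimes c_j\Big\|_{R\otimes C}\qquad(\star)$$

{\em Step 1: dilation.} By (2), $E$ takes its values in $R$. We therefore have a ucp map:
$$\Theta:(B(H)\otimes A)\otimes_{max}C\to B(L)\quad,\quad\Theta(X\otimes c)=\beta(E(X))\gamma(c)$$

Consider its minimal Stinespring dilation, on a Hilbert space $K\supset L$. It consists of two commuting representations $\pi:A\to B(K)$ and $\sigma:B(H)\otimes_{max}C\to B(K)$. The operator $\Theta(T\otimes a\otimes c)$ is the compression of $\pi(a)\sigma(T\otimes c)$ to $L$, and the vectors $\pi(a)\sigma(y)\eta$ with $\eta\in L$ span a dense subspace of $K$.

\medskip

{\em Step 2: $\sigma$ factorizes through $B(H)\otimes C$.} Set $E_0(T)=E(T\otimes1)$. By (1), this is a ucp map $B(H)\to D$. The compression of $\sigma$ to $L$ is the following composition:
$$B(H)\otimes_{max}C\;\xrightarrow{\,E_0\otimes Id\,}\;D\otimes_{max}C\;\xrightarrow{\,\beta\cdot\gamma\,}\;B(L)$$

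Since $D$ is commutative we have $D\otimes_{max}C=D\otimes C$, so this composition is continuous for the minimal norm. It therefore vanishes on the following ideal:
$$N=\ker\big(B(H)\otimes_{max}C\to B(H)\otimes C\big)$$

Let $n\in N$, $y\in B(H)\otimes_{max}C$ and $\eta\in L$. Since $(ny)^*(ny)\in N$, we obtain $\|\sigma(ny)\eta\|^2=0$. Thus, for any $a\in A$:
$$\sigma(n)\pi(a)\sigma(y)\eta=\pi(a)\sigma(ny)\eta=0$$

By minimality of the dilation, $\sigma(n)=0$.

\medskip

{\em Step 3: moving the brackets.} Consider the element:
$$z=\sum_j\delta(T_j)\otimes c_j\in B(H)\odot A\odot C$$

Since $E\circ\delta=Id$, we have $\Theta(z)=\sum_j\beta(T_j)\gamma(c_j)$. By Step 2 we can apply Proposition 1 to the pair $(\pi,\sigma)$, and by compressing to $L$ we obtain:
$$\Big\|\sum_j\beta(T_j)\gamma(c_j)\Big\|\leq\|z\|_{B(H)\otimes(A\otimes_{max}C)}$$

{\em Step 4: absorption.} Take a faithful representation of $A\otimes_{max}C$, given by commuting representations $\pi_1$ of $A$ and $\gamma_1$ of $C$. The unitary $U^{\pi_1}$ commutes with $1\otimes\gamma_1(C)$. Thus the image of $z$ in the corresponding faithful representation of $B(H)\otimes(A\otimes_{max}C)$ is:
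$$\sum_jU^{\pi_1}(T_j\otimes1)(U^{\pi_1})^*(1\otimes\gamma_1(c_j))=U^{\pi_1}\Big(\sum_jT_j\otimes\gamma_1(c_j)\Big)(U^{\pi_1})^*$$

The norm of this operator is at most $\|\sum_jT_j\otimes c_j\|_{R\otimes C}$. Together with Step 3, this proves $(\star)$.
\end{proof}

{\bf Remark.} The only things required from the norm of $A$ in the above are the LLP and the continuity of $\varphi$. This is why Theorems 1 and 2 apply to the full algebras as well as to the reduced ones.

\section{Discrete groups}

For a discrete group we can take all the spaces $H_i$ to be one-dimensional.

\begin{proof}[Proof of Theorem 1]
Let $A$ be a crossed product of $A_0$ by $\Gamma$ having the LLP. The case $A=C^*(\Gamma)$ corresponds to $A_0=\mathbb C$ and $\omega=1$. Since the norm of $A$ dominates the reduced one, there is a conditional expectation $A\to A_0$ vanishing on $A_0u_s$ for any $s\neq1$. Let $\varphi$ be its composition with some state of $A_0$.

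We use the construction in section 3 with $I=\Gamma$, $H_s=\mathbb C$ and $U_s=u_s$. Thus $H=l^2(\Gamma)$ and $D=l^\infty(\Gamma)$. Let $\lambda$ be the left regular representation of $\Gamma$.

We first check that $f\lambda_g$ is regular, for any $f\in l^\infty(\Gamma)$ and $g\in\Gamma$. The only entries of this operator which can be nonzero are those of index $(gt,t)$, and we have:
$$u_{gt}\,f(gt)\,u_t^*=f(gt)\,\overline{\omega(g,t)}\,u_g$$

So we can take $\delta(f\lambda_g)=f'\lambda_g\otimes u_g$, where $f'(gt)=f(gt)\overline{\omega(g,t)}$.

Now let $T\in B(H)$, $a\in A_0$ and $g\in\Gamma$. We have:
$$E(T\otimes au_g)_{st}=T_{st}\,\varphi(u_s^*au_gu_t)$$

Since $u_s^*au_gu_t\in A_0u_{s^{-1}gt}$, this number vanishes unless $s=gt$. Thus $E(T\otimes au_g)$ belongs to $l^\infty(\Gamma)\lambda_g$. This gives both conditions in Proposition 2, the first one being the case $a=1$, $g=1$.

We conclude that $R$ is nuclear. Its subalgebra $C^*_r(\Gamma)$ is therefore exact.
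\end{proof}

Theorem 1 applies to all the non-exact groups of \cite{gro}, \cite{os1}, \cite{os2}. These include groups having the Haagerup property \cite{os1}, and residually finite groups \cite{os2}. We obtain:

\begin{corollary}
If $\Gamma$ is not exact, then no completion of $\mathbb C[\Gamma]$ lying between $C^*(\Gamma)$ and $C^*_r(\Gamma)$ has the LLP. The same holds for the twisted group algebras of $\Gamma$.
\end{corollary}

For the reduced crossed products, the exactness of the group allows us to go further:

\begin{corollary}
Let $\Gamma$ be a discrete group acting on a unital exact $C^*$-algebra $A_0$. Then $A_0\rtimes_r\Gamma$ has the LLP if and only if it is nuclear. In particular, for an action on a compact space $X$, the algebra $C(X)\rtimes_r\Gamma$ has the LLP if and only if the action is amenable.
\end{corollary}

\begin{proof}
If $A_0\rtimes_r\Gamma$ has the LLP, then $\Gamma$ is exact by Theorem 1. The reduced crossed product of an exact algebra by an exact group is exact (\cite{boz}, Chapter 10), so $A_0\rtimes_r\Gamma$ is nuclear by Reminder (D). The converse is in Reminder (B). The last assertion follows from Anantharaman-Delaroche's theorem \cite{ade}, by which $C(X)\rtimes_r\Gamma$ is nuclear precisely when the action is amenable.
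\end{proof}

{\bf Remark.} When $X$ is a point we recover the theorem of \cite{zdt}. When $X=\beta\Gamma$ we find, by using \cite{oz1}, that the uniform Roe algebra of $\Gamma$ has the LLP if and only if $\Gamma$ is exact.

\section{Compact quantum groups}

Let $G$ be a compact quantum group, and let $A$ be a $C^*$-algebra of $G$. We use the construction in section 3 with $\varphi=h$, $I=\widehat G$ and $U_x=x$. Thus:
$$H=\bigoplus_{x\in\widehat G}H_x\quad,\quad D=l^\infty(\widehat G)$$

Each irreducible representation occurs here only once. This is needed for the first condition in Proposition 2, which would in general fail for the regular representation.

\begin{lemma}
Both conditions in Proposition 2 are satisfied.
\end{lemma}

\begin{proof}
Let $T\in B(H)$ and $w,x\in\widehat G$. By the orthogonality relations, the $(i,j)$ entry of the block $E(T\otimes1)_{wx}$ is:
$$\sum_{k,l}(T_{wx})_{kl}\,h(w_{ki}^*x_{lj})=\delta_{wx}\,\delta_{ij}\sum_l\frac{(T_{xx})_{ll}}{d_x\,\rho_{x,l}}$$

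Thus $E(T\otimes1)\in D$. Now let $u\in\widehat G$, and set $Y^{ab}=E(T\otimes u_{ab})$. From $(Id\otimes\Delta)x=x_{12}x_{13}$, in leg notation, and from the same formula for $w$, we obtain:
$$(Id\otimes\Delta)\big(w^*(T_{wx}\otimes u_{ab})x\big)=\sum_cw_{13}^*\,w_{12}^*\,(T_{wx}\otimes u_{ac}\otimes u_{cb})\,x_{12}\,x_{13}$$

We apply $h$ to the second leg. Since $(h\otimes Id)\Delta=h(\cdot)1$, this gives:
$$Y^{ab}_{wx}\otimes1=\sum_cw^*\,(Y^{ac}_{wx}\otimes u_{cb})\,x$$

This says that $Y^{ab}$ is regular, with $\delta(Y^{ab})=\sum_cY^{ac}\otimes u_{cb}$. Since the coefficients $u_{ab}$ span a dense subspace of $A$, we are done.
\end{proof}

Thus $R$ is nuclear whenever $A$ has the LLP. However, in contrast with the group case, $C_r(G)$ does not act naturally on $H$. In order to relate it to $R$, we construct some regular operators out of the fusion rules.

We fix $u\in\widehat G$, of dimension $n$. For any $x\in\widehat G$ we choose a decomposition of $u\otimes x$ into irreducibles. This is a finite family of coisometries $s\in Mor(u\otimes x,w)$, with $w\in\widehat G$ depending on $s$, such that $\sum s^*s=1$. We regard each $s$ as an edge, having source $x$ and target $w$.

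\begin{lemma}
The edges can be colored with finitely many colors, in such a way that two distinct edges of the same color have different sources and different targets.
\end{lemma}

\begin{proof}
If $w\subset u\otimes x$ then $x\subset\bar u\otimes w$, and so $\dim w\geq(\dim x)/n$. Since $u\otimes x$ has dimension $n\dim x$, there are at most $n^2$ edges with source $x$.

By Frobenius reciprocity, the number of edges with target $w$ is the number of irreducible components of $\bar u\otimes w$, counted with multiplicities. By the same argument, this is at most $n^2$.

Each edge thus shares its source or its target with fewer than $2n^2$ other edges. We can therefore well-order the edges, and color them one after the other with $2n^2$ colors.
\end{proof}

The edges of a given color $c$ define an injective map $\theta_c$, from a subset of $\widehat G$ into $\widehat G$. For $1\leq b\leq n$ we define $S^c_b\in B(H)$ as follows. If $s$ is the edge of color $c$ having source $x$, then:
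$$S^c_b\eta=s(e^u_b\otimes\eta)\in H_{\theta_c(x)}\qquad(\eta\in H_x)$$

If there is no such edge, we set $S^c_b=0$ on $H_x$. Since $\theta_c$ is injective, $\|S^c_b\|\leq1$. With $w=\theta_c(x)$, the fact that $s$ is an intertwiner reads:
$$\sum_iw_{ki}\,s_{i,bj}=\sum_{a,l}s_{k,al}\,u_{ab}\,x_{lj}$$

Equivalently, $w((S^c_b)_{wx}\otimes1)x^*=\sum_a(S^c_a)_{wx}\otimes u_{ab}$. Thus $S^c_b$ is regular.

We also define $f_c\in D$ by $f_c(x)=(d_x/d_{\theta_c(x)})^{1/2}$ on the domain of $\theta_c$, and by $f_c(x)=0$ elsewhere. This function is indeed bounded, because $x\subset\bar u\otimes\theta_c(x)$ gives $d_x\leq d_ud_{\theta_c(x)}$.

Let $\bar R\subset B(\bar H)$ be the conjugate algebra of $R$. It consists of the operators $\bar T$, with $T\in R$, whose matrix entries in the conjugate basis are the conjugates of those of $T$.

\begin{proposition}
$C_r(G)$ is a quotient of a $C^*$-subalgebra of $\bar R\otimes R$.
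\end{proposition}

\begin{proof}
Let $q$ be the projection of $\bar H\otimes H$ onto the subspace $\oplus_x\bar H_x\otimes H_x$. For $u\in\widehat G$, with the above notations, we set:
$$X^u_{ab}=\rho_{u,a}^{-1/2}\sum_c\overline{S^c_af_c}\otimes S^c_b\in\bar R\odot R$$

The term of color $c$ maps $\bar H_x\otimes H_y$ into $\bar H_{\theta_c(x)}\otimes H_{\theta_c(y)}$ when $x,y$ are both in the domain of $\theta_c$, and vanishes on it otherwise. Since $\theta_c$ is injective, this term preserves the range of $q$, and the range of $1-q$ as well. Thus $X^u_{ab}$ commutes with $q$.

Let $Q\subset\bar R\otimes R$ be the $C^*$-algebra generated by all the elements $X^u_{ab}$. The restriction to the range of $q$ is then a representation of $Q$, and we will show that its image is $C_r(G)$.

By the orthogonality relations, the following vectors form an orthonormal basis of the GNS space $L^2(G)$ of $h$:
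$$\varepsilon^x_{lj}=(d_x\,\rho_{x,l})^{1/2}\,x_{lj}$$

We identify $L^2(G)$ with the range of $q$, via $\varepsilon^x_{lj}\mapsto\bar e^x_l\otimes e^x_j$. The chosen decomposition of $u\otimes x$ gives the following formula, where the first sum is over the edges $s$ having source $x$, and where $w$ is the target of $s$:
$$u_{ab}\,x_{lj}=\sum_s\sum_{k,i}\overline{s_{k,al}}\;s_{i,bj}\;w_{ki}$$

Since $s(\rho_u\otimes\rho_x)=\rho_ws$, we have $\rho_{w,k}=\rho_{u,a}\,\rho_{x,l}$ whenever $s_{k,al}\neq0$. Therefore:
$$u_{ab}\,\varepsilon^x_{lj}=\rho_{u,a}^{-1/2}\sum_s\Big(\frac{d_x}{d_w}\Big)^{1/2}\sum_{k,i}\overline{s_{k,al}}\;s_{i,bj}\;\varepsilon^w_{ki}$$

The right hand side is precisely $X^u_{ab}(\bar e^x_l\otimes e^x_j)$. Thus the restriction of $X^u_{ab}$ to the range of $q$ is the left multiplication by $u_{ab}$ on $L^2(G)$. These operators generate $C_r(G)$, which is consequently the image of $Q$.
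\end{proof}

The two remaining theorems now follow.

\begin{proof}[Proof of Theorem 2]
Let $A$ be a $C^*$-algebra of $G$ having the LLP. By Lemma 2 and Proposition 2, the algebra $R$ is nuclear, and so is $\bar R\otimes R$. Since exactness passes to subalgebras and to quotients, Proposition 3 shows that $C_r(G)$ is exact.
\end{proof}

\begin{proof}[Proof of Theorem 3]
If $C_r(G)$ has the LLP, then it is exact by Theorem 2, and so it is nuclear by Reminder (D). Conversely, nuclear algebras have the LLP. Finally, when $h$ is a trace, $C_r(G)$ is nuclear if and only if $G$ is coamenable (\cite{ban}, Proposition 10, see also \cite{rua}).
\end{proof}

{\bf Remark.} Outside the Kac case, Theorem 3 reduces the question of whether the LLP for $C_r(G)$ implies coamenability to the same question for nuclearity. We do not settle this latter question here.

\end{document}
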